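\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{On the propagation of chaos and its optimal rate for Brownian particles with Coulomb interaction in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ Brownian particles in $\R^d$, $d\ge3$, with Coulomb repulsion and no cutoff. For initial data of finite entropy, energy and second moment, every limit of the empirical measure solves the nonlinear Fokker-Planck equation. If the initial density lies in the critical space $L^{d/2}$, the trajectories converge to independent McKean processes. For a class of positive initial densities we determine the exact order of convergence. It is $N^{-1}$ for $d=3$, $N^{-1}\log N$ for $d=4$ and $N^{-2/(d-2)}$ for $d\ge5$, both for the entropy per particle and for the marginals. In 3D, the law of $k$ particles is within $O(k/N)$ of the product law in total variation, uniformly in time for data with Gaussian tails.
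\end{abstract}

\section{Introduction}

Mean field theory describes a large system of weakly coupled particles through one particle that moves in the averaged field of the others. The description is justified when initially independent particles stay almost independent, a property called propagation of chaos \cite{sznitman}. For singular forces, one wants to know for which data this happens and how large the error is.

We address both questions for the system
\begin{equation}\label{model}
dX_t^{i,N}=b_i^N(t)\,dt+\sqrt2\,dB^i_t,\qquad b_i^N=\frac1N\sum_{j\ne i}F(X^{i,N}-X^{j,N}),\qquad 1\le i\le N,
\end{equation}
in $\R^d$, $d\ge3$. Here $F=-\nabla g$, where $g(x)=c_d|x|^{2-d}$ solves $-\Delta g=\delta_0$. One sequence of independent Brownian motions $B^i$ and one independent i.i.d.\ sequence of initial positions $X_0^i$, with density $\rho_0$, are used for all $N$. The expected limit of $\mu^N=\frac1N\sum_i\delta_{X^{i,N}}$ has time marginals solving
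\begin{equation}\label{pde}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho u),\qquad u=F*\rho=-\nabla h,\qquad h=g*\rho .
\end{equation}
Throughout the paper we assume
\begin{equation}\label{A}\tag{A}
\int\rho_0\log\rho_0<\infty,\qquad \int|x|^2\rho_0<\infty,\qquad \cE(\rho_0):=\tfrac12\ip{\rho_0}{g*\rho_0}<\infty .
\end{equation}
Under \eqref{A}, Li, Liu and Yu \cite{LLY} proved for $d=3$ that the limit points of $\mu^N$ are weak solutions of \eqref{pde}. They explained why their argument stops at $d=4$, and they obtained propagation of chaos under an unverified $L^2$ bound on the limit. Li and Liu \cite{LL} have recently verified that bound and proved convergence of the trajectories, for $d=3$ and $\rho_0\in H^m$, $m>3/2$. Our first result covers every dimension and lowers the regularity to the level that is invariant under the scaling of \eqref{pde}.

\begin{theorem*}[Informal version of Theorems \ref{thm:weak} and \ref{thm:chaos}]
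For every $d\ge3$, each limit point of $\mu^N$ is almost surely a weak solution of \eqref{pde} and belongs to $L^2((0,T)\times\R^d)$. If $\rho_0\in L^{d/2}$, the particles converge to independent solutions of the McKean equation driven by the same Brownian motions.
\end{theorem*}

For the rate of convergence we assume in addition that
\begin{equation}\label{B}\tag{B}
\rho_0(x)=\exp\big(-\alpha|x|^2+\psi_0(x)\big),\qquad \alpha\ge0,\quad \psi_0\text{ globally Lipschitz}.
\end{equation}
This covers power tails, exponential tails, and all compactly supported laws convolved with an isotropic Gaussian. Put
\[
\e_N=\begin{cases}N^{-1},&d=3,\\ N^{-1}\log N,&d=4,\\ N^{-2/(d-2)},&d\ge5,\end{cases}\qquad\qquad a_N=N\e_N .
\]

\begin{theorem*}[Informal version of Theorem \ref{thm:rate}]
Under \eqref{B}, the relative entropy of the $N$-particle law with respect to $\rho_t^{\otimes N}$ is $O(N\e_N)$. The $k$-marginal is within $O(k\e_N)$ of $\rho_t^{\otimes k}$ in the bounded Lipschitz distance. For $d=3$ it is within $O(k/N)$ in total variation. If $\alpha>0$, the entropy and total variation bounds are uniform in $t\ge0$.
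\end{theorem*}

\begin{theorem*}[Informal version of Theorem \ref{thm:lower}]
For every $d\ge3$ and every $\rho_0$ satisfying \eqref{B}, the order $\e_N$ is attained, both by the entropy per particle and by the error in the law of one particle.
\end{theorem*}

The exponent reflects close encounters. Two particles avoid each other below the distance $N^{-1/(d-2)}$, where $g/N$ is of order one. For $d\ge5$, the fraction of particles taking part in such an encounter is of order $\e_N$, and this shifts the one-particle law by the same order. In particular, the mean of $\sqrt N(\mu^N_t-\rho_t)$ is unbounded when $d\ge7$.

We now describe the closest earlier work and what is taken from it. The compactness method based on Fisher information comes from \cite{FHM,LY,LLY}. The use of the force dissipation to obtain the $L^2$ bound is from \cite{LL}. These papers estimate pair interactions, which is what restricts the dimension. We instead freeze all particles but one and estimate the total force.

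Quantitative results rest on the relative entropy method \cite{JW}, the modulated energy \cite{serfaty} and the modulated free energy of Bresch, Jabin and Wang \cite{BJW}; see also \cite{CRS,RS1}. For Coulomb forces these give at best $N^{-2/d}$ for the entropy per particle. Wang and Zhao \cite{WZ} and Delgadino, Gvalani and Rosenzweig \cite{DGR} reached $N^{-1}$ for regular limits and locally square integrable potentials, a class that contains the Coulomb potential for $d=3$ but not for $d\ge4$. By subadditivity, this gives $\sqrt{k/N}$ in total variation. It is remarked in \cite{WZ} that $N$-dependent partition function bounds can be obtained for $d\ge4$, and \cite{DGR} gives lower bounds on their divergence that are not expected to be optimal.

As in \cite{WZ}, we split $g$ by the heat kernel and dominate the commutator kernel by $g$. Our partition function estimate has a different proof and yields the exact order in every dimension. Removing a dilation from the velocity to reach large times is an idea of Rosenzweig and Serfaty \cite{RS2}. The rate $k/N$ was discovered by Lacker \cite{lacker} for regular forces and extended to $W^{-1,\infty}$ forces in \cite{swang}; the 3D Coulomb force is in neither class.

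Two questions are not settled here. We do not know whether the limit is unique under \eqref{A} alone, a hypothesis that is supercritical for \eqref{pde}. Also, the rates are proved only under \eqref{B}, which excludes compactly supported data.

The paper is arranged as follows. Section \ref{sec:setup} collects tools and known estimates. Section \ref{sec:limit} identifies the limit. Sections \ref{sec:rate} and \ref{sec:lower} contain the upper and lower bounds. Appendix \ref{app} provides the estimates on \eqref{pde} used there.

\section{Setup and existing results}\label{sec:setup}

We write $f_t^N$ for the law of $X_t=(X_t^{1,N},\dots,X_t^{N,N})$ and $f_t^{(k),N}$ for its $k$-marginal. The symbol $A\lesssim B$ means $A\le CB$, with $C$ independent of $N$ and $k$. For a signed measure on $(\R^d)^k$, the norm $\|\cdot\|_{\BL}$ is dual to the functions that are bounded by $1$ and $1$-Lipschitz in each of the $k$ variables.

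\subsection{Entropy and concentration}

Let $I(\rho)=\int|\nabla\rho|^2/\rho$, and let $H(\pi|\nu)=\int\log(d\pi/d\nu)\,d\pi$ be the unnormalized relative entropy. We often use the entropy inequality
\begin{equation}\label{DV}
\E_\pi\Phi\le H(\pi|\nu)+\log\int e^\Phi d\nu .
\end{equation}

\begin{lemma}[\cite{BLM}, Theorem 5]\label{lem:BLM}
Let $Y\ge0$ be a bounded function of independent variables $x_1,\dots,x_N$, and let $Y^{(i)}$ be obtained by replacing $x_i$ with an independent copy. If $\sum_i\E[(Y-Y^{(i)})_+^2\mid x_1,\dots,x_N]\le aY$, then $\log\E e^{\lambda(Y-\E Y)}\le a\lambda^2\E Y/(1-a\lambda)$ for $0<\lambda<1/a$.
\end{lemma}

The next lemma reduces the $k$-marginal to the first one. Its first step is the conditioning argument used for finite de Finetti theorems in \cite{BGK}.

\begin{lemma}\label{lem:finetti}
Let $f$ be a symmetric probability density on $(\R^d)^N$ and let $H=H(f|\rho^{\otimes N})$. For $1\le k\le N$, and for $\|\cdot\|$ equal to $\|\cdot\|_{L^1}$ or $\|\cdot\|_{\BL}$,
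\[
\|f^{(k)}-\rho^{\otimes k}\|\le k\|f^{(1)}-\rho\|+8(H+1)k/N .
\]
\end{lemma}

\begin{proof}
We may assume $k\le N/4$. Let $\nu_m$ be the conditional law of $x_{m+1}$ given $x_1,\dots,x_m$, and put $\delta_m=\E H(\nu_m|\rho)$. This sequence is nondecreasing with sum $H$, so $\delta_m\le H/(N-m)$.

Given $x_1,\dots,x_m$, the relative entropy of the law of the next $k$ variables with respect to $\nu_m^{\otimes k}$ has mean $\sum_{j<k}(\delta_{m+j}-\delta_m)$. Summing over $0\le m<N/2$ and telescoping gives at most $4k^2H/N$. Hence this mean is at most $8k^2H/N^2$ for some $m<N/2$. By Pinsker's inequality, $\|f^{(k)}-\E\nu_m^{\otimes k}\|_{L^1}\le4k\sqrt H/N$.

Let $\xi=\nu_m-\rho$ and $\rho_\theta=\rho+\theta\xi$. With $s_i=(\xi/\rho_\theta)(x_i)$, which has mean zero under $\rho_\theta$,
\[
\partial_\theta^2\rho_\theta^{\otimes k}=\Big[\Big(\sum s_i\Big)^2-\sum s_i^2\Big]\rho_\theta^{\otimes k},\qquad\text{so}\qquad \|\partial_\theta^2\rho_\theta^{\otimes k}\|_{L^1}\le2k\int\frac{\xi^2}{\rho_\theta}.
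\]
Since $\int_0^1(1-\theta)\int\xi^2/\rho_\theta\,d\theta=H(\nu_m|\rho)$, Taylor's formula gives
\[
\E\Big\|\nu_m^{\otimes k}-\rho^{\otimes k}-\sum_{i=1}^k\rho^{\otimes(i-1)}\otimes\xi\otimes\rho^{\otimes(k-i)}\Big\|_{L^1}\le2k\delta_m\le\frac{4kH}N .
\]
We conclude by noting that $\E\xi=f^{(1)}-\rho$.
\end{proof}

\subsection{The $N$-particle system}

Fix a smooth radial probability density $J$ supported in the unit ball, let $J_\eta=\eta^{-d}J(\cdot/\eta)$, and put $g_\eta=g*J_\eta$, $F_\eta=-\nabla g_\eta$. Then $g_\eta=g$ outside $B_\eta$, and
\begin{equation}\label{moll}
0\le g_\eta\le g,\qquad F_\eta(0)=0,\qquad\|F-F_\eta\|_{L^1}\lesssim\eta,\qquad 0\le z\cdot F_\eta(z)=|z||F_\eta(z)|\lesssim g_\eta(z).
\end{equation}
Let $U(X)=\frac1N\sum_{i<j}g(x_i-x_j)$, and define $U^\eta$ in the same way from $g_\eta$.

\begin{proposition}[\cite{LLY}, Theorem 2.1 with its proof and Propositions 2.1--2.3]\label{known}
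Let $d\ge3$, $T<\infty$, and assume \eqref{A}.
\begin{enumerate}
\item[(i)] System \eqref{model} has a unique global strong solution, without collisions. The solution with $F_\eta$ in place of $F$ coincides with it on $[0,T]$ with probability tending to $1$ as $\eta\to0$.
\item[(ii)] One has $\frac1N\E U(X_t)+\E\int_0^t|b_1^N|^2ds\le\cE(\rho_0)$ and $\sup_N\int_0^T\!\int|\nabla_{x_1}f_t^N|^2/f_t^N\,dt<\infty$. In particular $\sup_N\int_0^TI(f_t^{(1),N})\,dt<\infty$.
\item[(iii)] The laws of $\mu^N\in\mathbf P(C([0,T];\R^d))$ are tight. Every limit point $\mu$ in law satisfies $\mu_0=\rho_0$ a.s.\ and $\E\int_0^TI(\mu_t)\,dt<\infty$.
\end{enumerate}
\end{proposition}

These results are stated in \cite[Section 2]{LLY} for $\rho_0\in L^{2d/(d+2)}$, a condition used there only to make $\cE(\rho_0)$ finite.

\section{The limit measure is a weak solution in every dimension}\label{sec:limit}

\begin{definition}\label{def}
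A weakly continuous curve $(\rho_t)_{t\in[0,T]}$ of probability measures starting from $\rho_0$ is a dissipative weak solution of \eqref{pde} if $\int_0^T\big(I(\rho_t)+\int\rho_t|u_t|^2\big)dt<\infty$ and
\[
\ip{\rho_t}\phi=\ip{\rho_0}\phi+\int_0^t\ip{\rho_s}{\Delta\phi+u_s\cdot\nabla\phi}\,ds\qquad\text{for all }t\le T,\ \phi\in C_c^2(\R^d).
\]
\end{definition}

\begin{proposition}\label{prop:pde}
Let $\rho$ be a dissipative weak solution.
\begin{enumerate}
\item[(i)] For a.e.\ $t$, $\int\rho_t^2\le I(\rho_t)^{1/2}(\int\rho_t|u_t|^2)^{1/2}$.
\item[(ii)] Every $\rho_t$ has a density, and $\|(\rho_t-m)_+\|_q\le\|(\rho_0-m)_+\|_q$ for $m\ge0$ and $1\le q\le\infty$.
\item[(iii)] If $\rho_0\in L^{d/2}$, there is no other dissipative weak solution.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For a.e.\ $t$ we have $\rho\in W^{1,1}\cap L^{d/(d-2)}$, hence $u\in W^{1,1}_{\rm loc}$ and $\nabla\cdot u=\rho$. Also, $|\nabla\rho||u|$ and $\rho|u|$ are integrable. Let $\gamma$ be bounded and Lipschitz with $\gamma(0)=0$. The product rule \cite[(7.18)]{GT} applies to $\gamma(\rho)u$. This field and its divergence are integrable, so
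\begin{equation}\label{ibp}
\int\nabla\gamma(\rho)\cdot u=-\int\gamma(\rho)\rho .
\end{equation}
Take $\gamma(s)=\min(s,m)$, apply Cauchy--Schwarz, and let $m\to\infty$.

(ii) Let $\beta(0)=\beta'(0)=0$ and $0\le\beta''\in C_c(0,\infty)$. Put $j=\rho u-\nabla\rho$, and let the subscript $\eta$ denote convolution with $J_\eta$. Then
\[
\int\beta(\rho_\eta(t))-\int\beta(\rho_\eta(0))=\int_0^t\!\!\int\beta''(\rho_\eta)\nabla\rho_\eta\cdot j_\eta .
\]
Since $s\beta''(s)$ is bounded, Jensen's inequality bounds the integrand by $C\big((|\nabla\rho|^2+|j|^2)/\rho\big)_\eta$, which converges in $L^1$. We may therefore let $\eta\to0$. Using \eqref{ibp} with $\gamma'(s)=s\beta''(s)$, we get for a.e.\ $t$
\[
\int\beta(\rho_t)-\int\beta(\rho_0)\le\int_0^t\!\!\int\nabla\gamma(\rho)\cdot u\le0 .
\]
Approximating $(s-m)_+^q$ from below gives the bound for a.e.\ $t$. The case $q=1$ gives uniform integrability, and weak continuity then extends both claims to all $t$.

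(iii) We argue as in Serrin's uniqueness criterion. Let $\rho'$ be a second solution, with field $u'$, and put $\xi=\rho-\rho'$, $w=u-u'$. By (i), (ii) and the Hardy-Littlewood-Sobolev inequality,
\[
\rho,\rho'\in L^2_{t,x},\qquad u,u'\in L^\infty_tL^d_x,\qquad w\in L^\infty_tL^2_x,\qquad\|w\|_{2d/(d-2)}\lesssim\|\xi\|_2 .
\]
The flux in $\partial_t\xi=\Delta\xi-\nabla\cdot(\rho w+\xi u')$ thus lies in $L^2_tL_x^{2d/(d+2)}$, and we may test with $g*\xi$:
\[
\frac12\frac d{dt}\|w\|_2^2+\|\xi\|_2^2+\int\rho|w|^2=-\int\xi\,u'\cdot w .
\]
Write $u'=F*\min(\rho',m)+F*(\rho'-m)_+$. The first term is bounded by a constant $C_m$. By (ii), the second is small in $L^d$, uniformly in time, when $m$ is large. The right side is then at most $C_m\|\xi\|_2\|w\|_2+\frac12\|\xi\|_2^2$, and Gr\"onwall's inequality gives $w=0$.
\end{proof}

Let $T_m$ be the projection of $\R^d$ onto the closed ball of radius $m\ge1$, and put $u^{m,\delta}[\nu]=T_m(F_\delta*\nu)$. The following estimate replaces the bounds on pair interactions in \cite{LLY,LL}.

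\begin{lemma}\label{lem:force}
For $\delta\le1$, uniformly in $N$,
\[
\E\int_0^T|b_1^N-T_mb_1^N|\,dt\lesssim\frac1m,\qquad \E\int_0^T\big|T_mb_1^N-u^{m,\delta}[\mu_t^N](X_t^{1,N})\big|\,dt\lesssim m\delta^{1/d}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Proposition \ref{known}(ii). For the second, freeze $x_2,\dots,x_N$ and put $w(x)=\frac1N\sum_{j\ge2}(F-F_\delta)(x-x_j)$. The integrand is at most $\min(2m,|w(x_1)|)$. Since $\|w\|_{L^1}\lesssim\delta$, the set $S=\{|w|>\sqrt\delta\}$ has measure $\lesssim\sqrt\delta$, whatever the frozen positions are. Sobolev's inequality in $x_1$ gives
\[
\int_Sf_t^N\,dx_1\lesssim|S|^{2/d}\int\big|\nabla_{x_1}\sqrt{f_t^N}\big|^2dx_1\lesssim\delta^{1/d}\int\frac{|\nabla_{x_1}f_t^N|^2}{f_t^N}\,dx_1 .
\]
Integrate in the other variables and in time, and use Proposition \ref{known}(ii).
\end{proof}

\begin{theorem}\label{thm:weak}
Let $d\ge3$ and assume \eqref{A}. The time marginals $\rho_t$ of any limit point $\mu$ of $\mu^N$ almost surely form a dissipative weak solution of \eqref{pde}. Moreover,
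\[
\E\int_0^T\!\!\int\rho|u|^2\le\cE(\rho_0),\qquad\E\int_0^T\!\!\int\rho^2<\infty .
\]
\end{theorem}

\begin{proof}
For fixed $m,\delta,t$ and $\phi\in C_c^2$, the functionals
\[
\Theta(\nu)=\int_0^T\ip{\nu_s}{|u^{m,\delta}[\nu_s]|^2}ds,\qquad
\Psi(\nu)=\ip{\nu_t-\nu_0}\phi-\int_0^t\ip{\nu_s}{\Delta\phi+u^{m,\delta}[\nu_s]\cdot\nabla\phi}ds
\]
are bounded and continuous on $\mathbf P(C([0,T];\R^d))$. By exchangeability, It\^o's formula and Lemma \ref{lem:force},
\[
\E\Theta(\mu^N)\le\cE(\rho_0)+Cm^2\delta^{1/d},\qquad\E|\Psi(\mu^N)|\lesssim N^{-1/2}+m^{-1}+m\delta^{1/d}.
\]
Let $N\to\infty$ along the subsequence. For a.e.\ $s$, the measure $\mu_s$ has a density and $F_\delta*\mu_s=J_\delta*u_s\to u_s$ a.e. We can therefore let $\delta\to0$ by dominated convergence.

Now let $m\to\infty$. The first inequality gives the bound on $\rho|u|^2$. With this bound, the second gives the weak formulation almost surely for the given $t$ and $\phi$. A countable dense set of pairs $(t,\phi)$ and continuity give it for all pairs. The $L^2$ bound follows from Propositions \ref{prop:pde}(i) and \ref{known}(iii).
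\end{proof}

\begin{theorem}\label{thm:chaos}
Let $d\ge3$, and assume \eqref{A} and $\rho_0\in L^{d/2}$. Then \eqref{pde} has a unique dissipative weak solution $\rho$. The equation
\[
d\bar X^i_t=u_t(\bar X^i_t)\,dt+\sqrt2\,dB^i_t,\qquad\bar X_0^i=X_0^i,
\]
has a unique strong solution with time marginals $\rho_t$, and
\[
\lim_{N\to\infty}\E\sup_{t\le T}|X_t^{i,N}-\bar X^i_t|=0\qquad\text{for all }i\text{ and }T<\infty.
\]
In particular, $\mu^N$ converges in probability to the law of $\bar X^1$ in $\mathbf P(C([0,T];\R^d))$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} Theorem \ref{thm:weak} and Proposition \ref{prop:pde} give existence and uniqueness of $\rho$, and show that $\mu^N_t\to\rho_t$ in probability. Hence $u^{m,\delta}[\mu_t^N]\to u^{m,\delta}[\rho_t]$ uniformly, in probability. Since $\|f\|_{d/(d-1)}\lesssim I(f)^{1/2}$ for probability densities $f$,
\begin{equation}\label{approx}
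\E\int_0^T|u^{m,\delta}[\rho_t]-u_t|(X_t^{1,N})\,dt\lesssim\|u^{m,\delta}[\rho]-u\|_{L^2_tL^d_x}.
\end{equation}
The right side tends to zero as $\delta\to0$ and then $m\to\infty$. By Lemma \ref{lem:force}, the error $e^N=b_1^N-u_t(X_t^{1,N})$ therefore satisfies $\E\int_0^T|e^N|dt\to0$.

\textbf{Step 2.} We use the logarithmic estimate of Crippa and De Lellis \cite{CDL}. Outside a null set, $|u_t(x)-u_t(y)|\le|x-y|(\Gamma_t(x)+\Gamma_t(y))$, where $\Gamma_t$ is a multiple of the maximal function of $|\nabla u_t|$. We have $\|\Gamma_t\|_{d/2}\lesssim\|\rho_0\|_{d/2}$, so Sobolev's inequality gives
\[
\E\int_0^T\Gamma_t(X_t^{1,N})\,dt\lesssim\int_0^TI(f_t^{(1),N})\,dt\lesssim1.
\]
The process $Z=X^{1,N}-X^{1,N'}$ is absolutely continuous. Differentiating $\log(1+|Z|/\lambda)$, we obtain
\[
\E\log\Big(1+\lambda^{-1}\sup_{t\le T}|Z_t|\Big)\le C+\lambda^{-1}\E\int_0^T(|e^N|+|e^{N'}|)\,dt .
\]
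Let $N,N'\to\infty$ and then $\lambda\to0$. It follows that $X^{1,N}$ is Cauchy in probability for the uniform norm. It is also Cauchy in $L^1(\bbP)$, since $\sup_t|Z_t|$ is bounded in $L^2(\bbP)$.

\textbf{Step 3.} The limit $\bar X^1$ has marginals $\rho_t$. It solves the stated equation by Step 1, because \eqref{approx} also holds for $\bar X^1$. Each $\bar X^1_t$ is invariant under finite permutations of the pairs $(X_0^j,B^j|_{[0,t]})$, $j\ge2$. By the Hewitt--Savage law, it is a function of $(X_0^1,B^1|_{[0,t]})$. Thus the solution is strong and the $\bar X^i$ are i.i.d. Step 2 with zero errors gives uniqueness.
\end{proof}

\section{The rate of convergence}\label{sec:rate}

\subsection{Exponential estimates for the modulated energy}

Let $\rho$ be a probability density and $K$ a symmetric kernel. Write $K\rho(x)=\int K(x,y)\rho(y)\,dy$ and
\[
G_K(X)=\frac1N\sum_{i<j}K(x_i,x_j)-\sum_iK\rho(x_i)+\frac N2\ip\rho{K\rho}.
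\]
For $K=g(x-y)$ we write $G$; this is $N$ times the modulated energy. With $\tilde K=K-K\rho(x)-K\rho(y)+\ip\rho{K\rho}$ and $S_K=\frac1N\sum_{i<j}\tilde K(x_i,x_j)$, one has
\begin{equation}\label{SK}
|G_K-S_K|\le2\|K\rho\|_\infty,\qquad\|S_K\|_{L^2(\rho^{\otimes N})}\le\|K\|_{L^2(\rho^{\otimes2})}.
\end{equation}

\begin{lemma}\label{lem:static}
There are absolute constants $c_0,C>0$ such that, if $K\ge0$ and $\|K\rho\|_\infty\le c_0$, then
\[
\log\int e^{-G_K}d\rho^{\otimes N}\le C(1+A(K)),\qquad A(K):=\sup_x\int K(x,y)\min(K(x,y),N)\rho(y)\,dy .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We have $G_{(K-N)_+}\ge-N\|(K-N)_+\rho\|_\infty\ge-A(K)$. So we may assume $K\le N$, and then $\|K\|^2_{L^2(\rho^{\otimes2})}\le A(K)$. By \eqref{SK}, it suffices to consider $S_K$. Let the $x_i$ be i.i.d.\ with law $\rho$, let $c_0\le1/4$, and put
\[
D_j(x)=\frac1N\sum_{i<j}\tilde K(x_i,x),\qquad Y_j=N\int\omega(D_j)\rho,\qquad\omega(s)=\sqrt{1+s^2}-1,
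\]
for $j\le N+1$. Then $S_K=\sum_{j\le N}D_j(x_j)$, $\int D_j\rho=0$ and $D_j\ge-2c_0$. For $s\ge-1$ we have $e^{-2s}-1+2s\le C_1\omega(s)$. Therefore
\[
\E[e^{-2D_j(x_j)}\mid x_1,\dots,x_{j-1}]\le e^{C_1Y_j/N},
\]
and $\E\exp(-2S_K-\frac{C_1}N\sum_{j\le N}Y_j)\le1$. Write $D=D_{N+1}$ and $Y=Y_{N+1}$. By convexity, $Y_j\le\E[Y\mid x_1,\dots,x_{j-1}]$. The Cauchy--Schwarz and Jensen inequalities give
\[
(\E e^{-S_K})^2\le\E\exp\Big(\frac{C_1}N\sum_{j\le N}Y_j\Big)\le\E e^{C_1Y}.
\]

\textbf{Step 2.} Replace $x_i$ by an independent copy $x_i'$, and put $k_i(x)=K(x_i,x)+K(x_i',x)+c_0$. Convexity gives $Y-Y^{(i)}\le\int|\omega'(D)|k_i\rho$. Since $\int k_i\rho\le3c_0$,
\[
(Y-Y^{(i)})_+^2\le3c_0\int\omega'(D)^2k_i\rho .
\]
After averaging over the copies, $\sum_ik_i\le N(D+4c_0)$. Moreover, $\omega'(s)^2(|s|+1)\le3\omega(s)$. So Lemma \ref{lem:BLM} applies with $a=9c_0$. If $9c_0C_1\le1/2$, it yields
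\[
\log\E e^{C_1Y}\le2C_1\E Y\le C_1N\,\E\int D^2\rho\le C_1\|K\|^2_{L^2(\rho^{\otimes2})}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:static}
Let $\|\rho\|_\infty\le M\sigma^{-d/2}$ with $\sigma\ge1$. There are $c,C>0$, depending only on $d$ and $M$, such that the $\rho^{\otimes N}$-integral of each of the following functions is at most $e^{Ca_N}$:
\[
\text{(a) }e^{-c\sigma^{(d-2)/2}G_K}\ \text{ for }0\le K\le g,\qquad\text{(b) }e^{-2G},\qquad\text{(c) }e^{cG_K-G}\ \text{ for }|K|\le g .
\]
The same holds with $g_\eta$ in place of $g$, uniformly for small $\eta$.
\end{proposition}

\begin{proof}
Rescaling reduces (a) to $\sigma=1$. Then $\|g*\rho\|_\infty\lesssim1$ and
\[
A(g)\lesssim1+\int_0^1r\min(r^{2-d},N)\,dr\lesssim a_N,
\]
so Lemma \ref{lem:static} applies.

For (b), write $g=g^<+g^>$, where $g^<=\int_0^\tau p_s\,ds$, $p_s$ is the heat kernel, and $2\tau M=c_0$. Since $g^>$ is positive definite, $G_{g^>}\ge-g^>(0)/2$. Lemma \ref{lem:static} applies to $2g^<$. For small $\eta$ we have $0\le g_\eta-g^>\le g^<$, so the argument covers $g_\eta$ as well.

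For (c), write $cG_K-G=-(1-c)G-cG_{g-K}$ and use Cauchy--Schwarz, (a) and (b), after decreasing $c$.
\end{proof}

Put $\cF(\pi)=H(\pi|\rho^{\otimes N})+\E_\pi G$. By \eqref{DV}, (b) and (c), there is $C_0$ such that every probability measure $\pi$ satisfies
\begin{equation}\label{coercive}
\tfrac12H(\pi|\rho^{\otimes N})+a_N\le\cF(\pi)+C_0a_N,\qquad|\E_\pi G_K|\lesssim\cF(\pi)+C_0a_N\quad\text{if }|K|\le g .
\end{equation}

\subsection{The evolution of the entropy}

From now on we assume \eqref{A} and \eqref{B}. We fix $T\ge1$, with $T=\infty$ allowed when $\alpha>0$, and write $\sigma=1+t$. The quantities $G_K$ and $\cF$ are taken with respect to $\rho_t$. We put $Q_t=e^{-G}\rho_t^{\otimes N}$ and $H_t=H(f_t^N|\rho_t^{\otimes N})$.

Equation \eqref{pde} reads $\partial_t\rho+\nabla\cdot(\rho v)=0$ with $v=u-\nabla\log\rho$. Proposition \ref{prop:reg} shows that on $(0,T)$
\begin{equation}\label{reg}
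\|\rho_t\|_\infty\lesssim\sigma^{-d/2},\qquad v=\kappa(t)x+\tilde v,\qquad0\le\kappa\lesssim\sigma^{-1},\qquad\|\nabla\tilde v_t\|_\infty\lesssim t^{-1/2}\sigma^{-3/4}.
\end{equation}

\begin{proposition}\label{prop:dyn}
\begin{enumerate}
\item[(i)] For $t<T$, $H_t+|\cF(f_t^N)|\lesssim a_N$. For $t\le1$, $\cF(f_t^N)\le-\cE(\rho_0)+C\sqrt t\,a_N$.
\item[(ii)] There is $p>1$ with the following property. Let $\Omega\subset(\R^d)^N$ have $\rho_0^{\otimes N}$-measure $q>0$, and suppose that $G\le m$ on $\Omega$ at time $0$, with $m\ge0$. Then the law $f_t^\Omega$ of $X_t$ given $X_0\in\Omega$ satisfies
\[
\log\|f_t^\Omega/Q_t\|_{L^p(Q_t)}\le C\big(m+\log(1/q)+a_N\big),\qquad t<T.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first work with the system driven by $F_\eta$, for small $\eta$ with $N\eta^2\le1$. Its law solves $\partial_tf^\eta=L^*f^\eta$, where $L^*f=\nabla\cdot(\nabla f+f\nabla U^\eta)$. Define $G^\eta$, $Q^\eta$ and $\cF^\eta$ by replacing $U$ with $U^\eta$, leaving $h$ unchanged. Let $K_v=(v(x)-v(y))\cdot\nabla g(x-y)$, and let $K_v^\eta$ be the same kernel built from $g_\eta$. We have
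\[
\nabla_iQ^\eta+Q^\eta\nabla_iU^\eta=-Q^\eta v(x_i),\qquad K_v\rho=v\cdot\nabla h+\partial_th,\qquad\frac d{dt}\ip\rho h=\ip\rho{K_v\rho}.
\]
Together with the continuity equation, these give the identity behind the modulated free energy \cite{BJW,RS1}:
\[
\frac{L^*Q^\eta-\partial_tQ^\eta}{Q^\eta}=\cC:=\frac1N\sum_{i<j}K_v^\eta(x_i,x_j)-\sum_iK_v\rho(x_i)+\frac N2\ip\rho{K_v\rho}.
\]
The ratio $R=f^\eta/Q^\eta$ solves a linear parabolic equation whose drift grows at most linearly and whose potential $\cC$ lies in $L^1_{\rm loc}(dt;L^\infty)$. The initial ratios used below are bounded, so $R$ is bounded on finite time intervals. Integration by parts with cutoffs gives, for $\beta(s)=s\log s$ or $\beta(s)=s^p$,
\begin{equation}\label{beta}
\frac d{dt}\int\beta(R)Q^\eta=-\int\beta''(R)|\nabla R|^2Q^\eta+\int(R\beta'(R)-\beta(R))\,\cC\,Q^\eta .
\end{equation}

\textbf{Step 2.} Since $g_\eta=g$ outside $B_\eta$, we have $|G^\eta-G_{g_\eta}|\lesssim1$ and $|\cC-G_{K_v^\eta}|\lesssim\sigma^{-d/2}\|\nabla v\|_\infty$. In particular, \eqref{coercive} holds for $\cF^\eta$ and $g_\eta$, after increasing $C_0$.

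Split $K_v^\eta=K^\eta_{\tilde v}-\kappa\,z\cdot F_\eta(z)$, where $z=x-y$. By \eqref{moll}, $|K^\eta_{\tilde v}|\lesssim\|\nabla\tilde v\|_\infty g_\eta$, so \eqref{coercive} applies to the first part. The second part is a nonpositive kernel. By Proposition \ref{prop:static}(a) and \eqref{DV}, its contribution under $\pi$ is at most $C\kappa\sigma^{-(d-2)/2}(H(\pi|\rho_t^{\otimes N})+a_N)$. Hence, for every $\pi$,
\begin{equation}\label{comm}
\E_\pi\cC\le\Lambda(t)\big(\cF^\eta(\pi)+C_0a_N\big),\qquad\Lambda(t)=Ct^{-1/2}\sigma^{-3/4}\in L^1(0,\infty).
\end{equation}

\textbf{Step 3.} Take $\beta(s)=s\log s$ in \eqref{beta}. At time zero, $\cF^\eta(\rho_0^{\otimes N})\le\E G(X_0)=-\cE(\rho_0)$. Gr\"onwall's inequality and \eqref{coercive} give (i) for the regularized system, and also
\begin{equation}\label{diss}
\int_0^1\!\!\int|\nabla\log R|^2f_t^\eta\,dX\,dt\lesssim a_N .
\end{equation}
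By Proposition \ref{known}(i), $f_t^\eta\to f_t^N$ in $L^1$. Lower semicontinuity and \eqref{coercive} prove (i).

\textbf{Step 4.} For (ii) we let the exponent depend on time, as in \cite{gross}. Define $p(t)$ by $1-1/p(t)=\frac12\exp(-\int_0^t\Lambda)$, so that $p'=-\Lambda p(p-1)$. Put $Z=\int R^pQ^\eta$ and $\pi=R^pQ^\eta/Z$. Then $p\,\E_\pi\log R=\cF^\eta(\pi)+\log Z$. By \eqref{beta} and \eqref{comm},
\[
(\log Z)'\le(p-1)\E_\pi\cC+p'\E_\pi\log R\le(p-1)\Lambda\,(C_0a_N-\log Z).
\]
Thus $y=\log Z/(p-1)$ satisfies $y'\le\Lambda(y+C_0a_N)$. Initially $R=\mathbf 1_\Omega e^{G^\eta}/q\le e^m/q$, so $y(0)\le m+\log(1/q)$. Apply Gr\"onwall's inequality, and let $\eta\to0$ by Fatou's lemma. The mass of $Q_t$ is at most $e^{Ca_N}$, so H\"older's inequality lets us replace $p(t)$ by $\inf_tp(t)>1$.
\end{proof}

\subsection{The marginals}

Put $\xi_t=f_t^{(1),N}-\rho_t$. For $\phi\in C_b^2$, let $K^\phi(x,y)=(\nabla\phi(x)-\nabla\phi(y))\cdot F(x-y)$. It\^o's formula and symmetrization give
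\begin{equation}\label{one}
\frac d{dt}\ip{\xi_t}\phi=\ip{\xi_t}{\Delta\phi+K^\phi\rho_t}+\frac1N\E G_{K^\phi}(X_t).
\end{equation}
Applying this to $\phi_s=e^{(t-s)\Delta}\phi$, we obtain
\begin{equation}\label{duhamel}
\ip{\xi_t}\phi=\int_0^t\Big(\ip{\xi_s}{K^{\phi_s}\rho_s}+\frac1N\E G_{K^{\phi_s}}(X_s)\Big)ds .
\end{equation}

\begin{theorem}\label{thm:rate}
Let $d\ge3$ and assume \eqref{A} and \eqref{B}. For every finite $T$ there is $C$ such that, for all $N\ge2$, $1\le k\le N$ and $t\le T$,
\begin{enumerate}
\item[(i)] $H(f_t^N|\rho_t^{\otimes N})\le CN\e_N$;
\item[(ii)] $\|f_t^{(k),N}-\rho_t^{\otimes k}\|_{\BL}\le Ck\e_N$;
\item[(iii)] $\|f_t^{(k),N}-\rho_t^{\otimes k}\|_{L^1}\le Ck/N$ if $d=3$.
\end{enumerate}
If $\alpha>0$, the constants in (i) and (iii) do not depend on $T$.
\end{theorem}

\begin{proof}
Claim (i) is in Proposition \ref{prop:dyn}. By Lemma \ref{lem:finetti}, it suffices to prove (ii) and (iii) for $k=1$. Write $\tau=t-s$.

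\textbf{Step 1.} We have $|K^\phi|\lesssim\|\nabla^2\phi\|_\infty g$ and $|\nabla_xK^\phi|\lesssim\|\nabla^2\phi\|_\infty|F|$. By \eqref{coercive} and Proposition \ref{prop:dyn}(i),
\begin{equation}\label{Kphi}
\|K^\phi\rho_s\|_{W^{1,\infty}}\lesssim\|\nabla^2\phi\|_\infty,\qquad|\E G_{K^\phi}|\lesssim a_N\|\nabla^2\phi\|_\infty .
\end{equation}
If $\phi$ is $1$-Lipschitz, then $\|\nabla^2\phi_s\|_\infty\lesssim\tau^{-1/2}$. So \eqref{duhamel} gives $\|\xi_t\|_{\BL}\lesssim\int_0^t\tau^{-1/2}(\|\xi_s\|_{\BL}+\e_N)\,ds$. On finite intervals this implies
\begin{equation}\label{BL1}
\|\xi_t\|_{\BL}\lesssim\sqrt t\,\e_N,
\end{equation}
which proves (ii).

\textbf{Step 2.} Let $d=3$. For merely bounded $\phi$, \eqref{Kphi} produces the nonintegrable factor $1/\tau$, so we need a better bound.

Decompose the initial configurations into $\Omega_1=\{G\le1\}$ and $\Omega_m=\{m-1<G\le m\}$, $m\ge2$. Let $q_m$ be their probabilities, omit those with $q_m=0$, and put $\ell_m=m+\log(1/q_m)$. Since $g\in L^2(\rho_0^{\otimes2})$, \eqref{SK} gives $\sum q_mm^2\lesssim1$. Treating the indices with $q_m\le e^{-m}$ separately, we deduce that $\sum q_m\ell_m^2\lesssim1$.

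Let $|K|\le g$ and $\theta=\|K\|_{L^2(\rho_s^{\otimes2})}+\|K\rho_s\|_\infty$. Proposition \ref{prop:static} and \eqref{SK} give
\[
\int e^{c|G_K|}dQ_s\lesssim1,\qquad\int|G_K|\,dQ_s\le\|G_K\|_{L^2(\rho_s^{\otimes N})}\|e^{-G}\|_{L^2(\rho_s^{\otimes N})}\lesssim\theta .
\]
By interpolation, $\|G_K\|_{L^{p^*}(Q_s)}\lesssim\theta^{c'}$ for some $c'>0$, where $p^*$ is conjugate to the exponent of Proposition \ref{prop:dyn}(ii). That proposition and H\"older's inequality give
\[
\E[e^{c|G_K|/p^*}\mid\Omega_m]\lesssim e^{C\ell_m},\qquad\E[|G_K|\mid\Omega_m]\lesssim e^{C\ell_m}\theta^{c'}.
\]
Applying Jensen's inequality to the first bound, we arrive at
\begin{equation}\label{pieces}
\E|G_K(X_s)|\lesssim\sum_mq_m\min(\ell_m,e^{C\ell_m}\theta^{c'}).
\end{equation}

\textbf{Step 3.} Let $\|\phi\|_\infty\le1$. Then $|K^{\phi_s}|\le C\tau^{-1}g(z)\min(1,\sqrt\tau/|z|)$. Apply \eqref{pieces} to $K=\tau K^{\phi_s}/C$. By \eqref{reg}, $\||F|*\rho_s\|_\infty\lesssim(1+s)^{-1}$, and
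\[
\theta\lesssim\tau^{1/4}(1+s)^{-3/4}+\tau^{1/2}(1+s)^{-1}\lesssim(\tau/t)^{1/4}\qquad\text{for }s\ge t/2 .
\]
Therefore
\[
\int_0^t\E|G_{K^{\phi_s}}|\,ds\lesssim\sum_mq_m\Big(\ell_m+\int_0^{t/2}\min\big(\ell_m,e^{C\ell_m}(\tau/t)^{c'/4}\big)\frac{d\tau}\tau\Big)\lesssim\sum_mq_m\ell_m^2\lesssim1 .
\]
Now \eqref{duhamel} gives
\[
\|\xi_t\|_{L^1}\lesssim\frac1N+\int_0^t(t-s)^{-1/2}(1+s)^{-1}\|\xi_s\|_{L^1}\,ds .
\]
This proves (iii) on finite intervals. The integral of the kernel tends to zero as $t\to\infty$, so the bound is uniform in time when $\alpha>0$.
\end{proof}

\section{The rates cannot be improved}\label{sec:lower}

We first show that a law with as little dissipation as in \eqref{diss} must have a depleted supply of close pairs, which costs entropy.

\begin{proposition}\label{prop:lower}
Let $d\ge4$. There is $c>0$ such that $\liminf_Na_N^{-1}\int_{t_1}^{t_2}H_t\,dt\ge c(t_2-t_1)$ whenever $0\le t_1<t_2\le1$.
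\end{proposition}

\begin{proof}
\textbf{Step 1.} Put
\[
r=N^{-1/(d-2)},\qquad\ell=N^{-1/d},\qquad\bar r=rN^\delta,\qquad\delta=\frac1{d(d-2)(d+1)} .
\]
Then $N^{(d+1)\delta}r/\ell\to0$ and $N^2r^d=Nr^2\le a_N$. Fix a ball $\mathcal O$ with $\rho_t(\mathcal O)\le1/2$ for $t\le1$. By Proposition \ref{prop:reg}, $\rho_t\asymp1$ and $|\nabla\rho_t|+|v_t|\lesssim1$ on $\mathcal O$. Choose $\asymp N$ disjoint cubes $\cQ\subset\mathcal O$ of side $\ell$, and let $\cQ'$ be the concentric cube of side $\ell/3$.

Call a pair $i<j$ \emph{active} if $|x_i-x_j|<\bar r$, its midpoint lies in some $\cQ'$, and no other particle lies in $\cQ$. Let $n$ be the number of active pairs.

Under $\rho_t^{\otimes N}$, the points in $\mathcal O$ have bounded density with respect to the Poisson process of intensity $N\rho_t$. Indeed, this density is $\bbP(\mathrm{Poi}(N\rho_t(\mathcal O^c))=N-k)/\bbP(\mathrm{Poi}(N)=N)$ on configurations of $k$ points. The cubes are independent under the Poisson law. So for a uniformly bounded even function $\varphi$ supported in $B_{\bar r}$,
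\begin{equation}\label{poisson}
\log\int\exp\Big(\sum_{\rm active}\varphi(x_i-x_j)\Big)d\rho_t^{\otimes N}\le C+\vartheta N^2\int(e^\varphi-1)\,dz+CN^2\bar r^{\,d+1},
\end{equation}
where $\vartheta=\frac12\sum_\cQ e^{-N\rho_t(\cQ)}\int_{\cQ'}\rho_t^2\asymp1$. The last term is $o(a_N)$. Taking $\varphi=\mathbf 1_{B_{\bar r}}$ and using \eqref{DV} and $H_t\lesssim a_N$, we get $\E n(X_t)\lesssim a_NN^{d\delta}$.

\textbf{Step 2.} Let $0\le\chi\le1$ be smooth and radial, supported in $r<|z|<\bar r$, equal to $1$ for $2r\le|z|\le\bar r/2$, and with $|\nabla\chi|\lesssim1/|z|$. Define
\[
V(z)=-\frac{\chi g}Nz,\qquad\zeta=-2\nabla\cdot V+\frac2NV\cdot\nabla g,\qquad Y=\sum_{\rm active}\zeta(x_i-x_j).
\]
Then $|V|\lesssim r$, $|z||V|\lesssim r^2$, and $|\zeta|\lesssim g/N\lesssim1$ on the support of $\chi$. Moreover,
\[
N^2\int\zeta=2(d-2)\int\chi g^2\asymp a_N,\qquad N^2\int\zeta^2\lesssim a_N .
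\]
For a small fixed $\lambda>0$ and large $N$, \eqref{poisson} therefore gives $\log\int e^{-\lambda Y}d\rho_t^{\otimes N}\le-ca_N$. By \eqref{DV},
\[
H_t\ge ca_N-\lambda\,\E Y(X_t).
\]
It remains to prove that $\int_{t_1}^{t_2}\E Y\,dt=o(a_N)$.

\textbf{Step 3.} Let $\mathbf V$ be the vector field on $(\R^d)^N$ whose $i$th and $j$th components are $V(x_i-x_j)$ and $-V(x_i-x_j)$ for each active pair, and whose other components vanish. Moving $x_i$ and $x_j$ in opposite directions changes neither their midpoint nor the other particles. Hence $\nabla\cdot\mathbf V=2\sum_{\rm active}\nabla\cdot V$ in distributions. Also, $|\mathbf V|^2\lesssim r^2n$.

In \eqref{diss}, $\nabla_i\log R=\nabla_i\log f^\eta+\nabla_iU^\eta+v(x_i)$. Pair this with $\mathbf V$, integrate by parts, and apply Cauchy--Schwarz. For small $\eta$, the resulting integrand is bounded and independent of $\eta$, so we may let $\eta\to0$. We obtain
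\[
\Big|\int_{t_1}^{t_2}\E\Big[Y+\sum_{\rm active}V(x_i-x_j)\cdot\big(E_\cQ(x_i)-E_\cQ(x_j)+v(x_i)-v(x_j)\big)\Big]dt\Big|\lesssim rN^{d\delta/2}a_N ,
\]
where $E_\cQ=\frac1N\sum_{x_k\notin\cQ}\nabla g(\cdot-x_k)$ and $\cQ$ is the cube of the pair. The right side is $o(a_N)$. So is the term with $v$, which is $O(r\E n)$.

Let $x_\cQ$ be the center of $\cQ$. For an active pair,
\[
|E_\cQ(x_i)-E_\cQ(x_j)|\lesssim|x_i-x_j|W_\cQ,\qquad W_\cQ=\frac1N\sum_k(\ell+|x_\cQ-x_k|)^{-d}.
\]
The convolution of $(\ell+|z|)^{-d}$ with itself is $\lesssim\ell^{-2}(\ell+|z|)^{2-d}$. Consequently,
\[
\sum_\cQ W_\cQ^2\lesssim\frac{\ell^{-d-2}}{N^2}\sum_{k,l}(\ell+|x_k-x_l|)^{2-d}\lesssim\ell^{-2}(U+N).
\]
Each cube contains at most one active pair, and $\E U\lesssim N$. By Cauchy--Schwarz, the term with $E_\cQ$ is at most
\[
Cr^2(\E n)^{1/2}N^{1/2}\ell^{-1}\lesssim\frac r\ell N^{d\delta/2}a_N=o(a_N).\qedhere
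\]
\end{proof}

\begin{theorem}\label{thm:lower}
Let $d\ge3$ and assume \eqref{A} and \eqref{B}. There are $c,t_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For $d\ge4$ and $0<t\le1$, $\liminf_N(N\e_N)^{-1}\int_0^tH(f_s^N|\rho_s^{\otimes N})\,ds\ge ct$.
\item[(ii)] For $d=3$ and every $t>0$, both $\|f_t^N-\rho_t^{\otimes N}\|_{L^1}$ and $H(f_t^N|\rho_t^{\otimes N})$ have positive lower limits.
\item[(iii)] For every $d\ge3$ and $0<t\le t_0$, $\liminf_N\e_N^{-1}\|f_t^{(1),N}-\rho_t\|_{\BL}\ge ct$.
\end{enumerate}
In particular, the bound $k/N$ in 3D is attained at both $k=1$ and $k=N$.
\end{theorem}

\begin{proof}
Claim (i) is Proposition \ref{prop:lower}.

For (ii), let $\bar x$ be the mean of $\rho_t$, which is constant in time, and let $\Sigma_t$ be its covariance. The forces cancel in $\sum_iX_t^{i,N}$. So $N^{-1/2}\sum_i(x_i-\bar x)$ converges in law to $\mathcal N(0,\Sigma_0+2t\,\mathrm{Id})$ under $f_t^N$, and to $\mathcal N(0,\Sigma_t)$ under $\rho_t^{\otimes N}$. These limits differ, because
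\[
\operatorname{tr}\Sigma_t=\operatorname{tr}\Sigma_0+2dt+(d-2)\int_0^t\ip{\rho_s}{h_s}\,ds .
\]
This gives the $L^1$ bound, and Pinsker's inequality gives the entropy bound.

For (iii), write $\E G(X_s)=\cF(f_s^N)-H_s$. We use Proposition \ref{prop:dyn}(i), together with $H_s\ge0$ if $d=3$ and with (i) if $d\ge4$. For some $c_1>0$ and all $t\le1$,
\begin{equation}\label{negative}
\int_0^t\E G\,ds\le\big(-c_1t+Ct^{3/2}+o(1)\big)a_N .
\end{equation}
Let $\phi$ be the bounded function with $\phi(0)=0$ and $\nabla\phi(x)=x\chi_0(|x|/L)$. Here $L\ge1$, and $\chi_0$ is a smooth nonincreasing cutoff equal to $1$ on $[0,1]$. Then $-C\,\mathrm{Id}\le\nabla^2\phi\le\mathrm{Id}$. So the kernel $K'=(d-2)g-K^\phi$ satisfies $0\le K'\le Cg$ and vanishes on $B_L\times B_L$.

The densities $\rho_s$, $s\le1$, are tight and uniformly Lipschitz, so they tend to zero uniformly at infinity. Hence $\|K'\rho_s\|_\infty$ and $A(K')/a_N$ tend to zero as $L\to\infty$, uniformly in $N$ and $s$. Given $\lambda\ge1$, Lemma \ref{lem:static} applies to $\lambda K'$ for large $L$, and \eqref{DV} gives
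\[
-\E G_{K'}\le\lambda^{-1}\big(H_s+C+C\lambda^2A(K')\big).
\]
Choose $\lambda$ and then $L$ so that this is at most $c_1a_N/2$.

By \eqref{Kphi}, $\Delta\phi+K^\phi\rho_s$ is bounded in $W^{1,\infty}$. Inserting \eqref{BL1} and \eqref{negative} in \eqref{one}, we find
\[
\ip{\xi_t}\phi\le\big(-\tfrac12c_1t+Ct^{3/2}+o(1)\big)\e_N .
\]
Since $\phi$ is a fixed bounded Lipschitz function, (iii) follows for small $t_0$.
\end{proof}

\appendix
\section{Notes on the solution of the limit equation}\label{app}

\begin{proposition}\label{prop:reg}
Assume \eqref{A} and \eqref{B}. The solution $\rho$ is positive, and smooth for $t>0$. It satisfies \eqref{reg} and $\|\nabla\rho_t\|_\infty+\|\tilde v_t\|_\infty\lesssim1$ on finite time intervals, and on $(0,\infty)$ if $\alpha>0$.
\end{proposition}

\begin{proof}
We treat $\alpha>0$. For $\alpha=0$ the same proof applies on finite intervals, with $\kappa=0$ and without the moment estimate in Step 1.

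\textbf{Step 1.} The density $\rho_0$ is bounded and Lipschitz. By Proposition \ref{prop:pde}(ii), $\rho$ and $u$ are bounded, so $\rho$ is smooth for $t>0$. Since $\nabla\cdot u\ge0$, Nash's argument (see \cite{CL}) gives $\|\rho_t\|_\infty\lesssim\sigma^{-d/2}$. Hence $\||F|*\rho_t\|_\infty\lesssim\sigma^{-(d-1)/2}$.

Apply parabolic gradient estimates at scale $\sqrt\sigma$ to $\partial_t\rho=\Delta\rho-u\cdot\nabla\rho-\rho^2$, using Duhamel's formula for $t\le1$. This gives $\|\nabla\rho_t\|_\infty\lesssim\sigma^{-(d+1)/2}$, and then $\|\nabla u_t\|_\infty\lesssim\sigma^{-d/2}$.

As $\int_0^t\|u\|_\infty\lesssim\sqrt\sigma$, the rescaled density $\hat\rho(y)=\sigma^{d/2}\rho_t(\sqrt\sigma y)$ has all moments bounded uniformly in $t$. It is also bounded in $W^{1,\infty}$, so $y\hat\rho$ is bounded in $L^1\cap C^{1/2}$. The identity $x\cdot u=(d-2)h+\sum_jF_j*(x_j\rho)$ now shows that $x\cdot u$ is bounded and that $\|\nabla(x\cdot u)\|_\infty\lesssim\sigma^{-(d-1)/2}$.

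\textbf{Step 2.} Put $s(t)=1+4\alpha t$ and $\kappa=2\alpha/s$. The function $\gamma=s^{-d/2}e^{-\alpha|x|^2/s}$ solves the heat equation, and $w=\rho/\gamma$ solves
\[
\partial_tw=\Delta w-(2\kappa x+u)\cdot\nabla w+\Phi w,\qquad\Phi=\kappa\,x\cdot u-\rho,\qquad\|\nabla\Phi_t\|_\infty\lesssim\sigma^{-2}.
\]
We have the Feynman--Kac representation
\[
w(t,x)=\E\exp\Big(\psi_0(Z_t)+\int_0^t\Phi(t-\tau,Z_\tau)\,d\tau\Big),
\]
where $Z_0=x$ and $dZ_\tau=-(2\kappa x+u)(t-\tau,Z_\tau)\,d\tau+\sqrt2\,dB_\tau$. Indeed, $\gamma$ times the right side is a bounded solution of the linear equation satisfied by $\rho$.

Since $2\kappa=s'/s$ and $\int_0^\infty\|\nabla u\|_\infty<\infty$, two copies of $Z$ with the same noise satisfy $|Z_\tau-Z'_\tau|\lesssim|x-x'|\,s(t-\tau)/s(t)$. Therefore $q=\nabla\log w$ obeys
\[
\|q_t\|_\infty\lesssim\sigma^{-1}\Big(1+\int_0^t(1+t')\|\nabla\Phi_{t'}\|_\infty dt'\Big)\lesssim\sigma^{-3/4}.
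\]

\textbf{Step 3.} The field $q$ solves
\[
\partial_tq+2\kappa\,x\cdot\nabla q=\Delta q+(2q-u)\cdot\nabla q+\big(\nabla\Phi-2\kappa q-(\nabla u)^Tq\big).
\]
The change of variables $x\mapsto x/s$ removes the term $x\cdot\nabla q$, and $s$ varies by at most a factor $2$ on $[t/2,t]$. On that interval the remaining drift is $O(t^{-1/2})$ and the source is $O(\sigma^{-7/4})$. The interior gradient estimate at scale $\sqrt t$ gives
\[
\|\nabla q_t\|_\infty\lesssim t^{-1/2}\sigma^{-3/4}+t^{1/2}\sigma^{-7/4}\lesssim t^{-1/2}\sigma^{-3/4}.
\]
Finally, $v=\kappa x+\tilde v$ with $\tilde v=u-q$, which proves the claim.
\end{proof}

\end{document}
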